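\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\hX}{\widehat X}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\dR}{\mathrm{dR}}
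\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[The Chabauty--Kim method for ball quotients]{The Chabauty--Kim method for ball quotients over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{tocdepth}{1}

\begin{abstract}
The Chabauty--Kim method confines the rational points of a variety to the zeroes of $p$-adic iterated integrals. Nearly everything known about its scope concerns curves. We show that, after a finite descent, it applies unconditionally to the compact Shimura varieties attached to Hermitian forms of signature $(n,1)$, in every dimension $n\geq 2$ and over arbitrary number fields: the set of $p$-adic points it produces is finite outside finitely many totally geodesic subvarieties. The same follows for the finite descent locus. This addresses a question of Dogra. The main ingredients are a large supply of iterated integrals of theta series, and a bound on localisation maps in Galois cohomology obtained from global reciprocity in a $p$-adic family of weights.
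\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth compact quotient of the complex ball by an arithmetic lattice coming from a Hermitian form, defined over a number field $K$. Faltings' theorems imply that $X(K)$ is finite \cite{Ull,DR}, but they do not locate $X(K)$ among the $p$-adic points. For curves, this is what the Chabauty--Kim method is designed to do \cite{Kim05,Kim09}. In his work on the method over number fields, Dogra asked whether it can be applied to the higher dimensional Shimura varieties of Dimitrov and Ramakrishnan \cite[Remark 1.4]{Dog}. This paper treats the compact ones.

We first fix the objects involved. Let $E\subset\C$ be a CM field whose maximal real subfield $F$ is not $\Q$. Let $V$ be a Hermitian space over $E$ of dimension $N=n+1\geq 3$, of signature $(n,1)$ at the given archimedean place and positive definite at the others. Put $G=\mathrm U(V)$. For a neat compact open subgroup $\cK\subset G(\A_f)$, the Shimura variety $\Sh_\cK$ is smooth and projective of dimension $n$ over $E$. Let $X$ be a geometrically connected component of it, defined over a number field $K\supset E$.

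The unipotent fundamental group of $X$ can be trivial, so the method has to be combined with descent. If $\cK'\subset\cK$ is open and normal, then $\Sh_{\cK'}\to\Sh_\cK$ restricts to a $\cK/\cK'$-torsor over $X$. By a \emph{cover of level $\cK'$} we mean a geometrically connected component $Y$, defined over $K$, of the twist of this torsor by a homomorphism $G_K\to\cK/\cK'$. Each such $Y$ has Chabauty--Kim sets $Y(K\otimes\Q_p)_k$, recalled in section \ref{sec:CK}. Let $X(K\otimes\Q_p)_{\cK',k}$ be the union of their images in $X$, and let $X(K_v)_{\cK',k}$ be its projection to a place $v\mid p$. These sets decrease as $\cK'$ shrinks and $k$ grows, and
\[
X(K_v)\supset X(K_v)_{\cK',k}\supset X(K).
\]

\subsection{Main results}

\begin{theorem}\label{main}
Let $p$ be a prime which splits completely in $K$. There exist $\cK'$ and $k$ such that, for every $v\mid p$, the set $X(K_v)_{\cK',k}$ is contained in the union of a finite set and finitely many proper totally geodesic subvarieties of $X$.
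\end{theorem}

For surfaces, the method therefore leaves finitely many points and finitely many Shimura curves. The theorem assumes no conjecture and no bound on a Mordell--Weil rank, and $X$ may have bad reduction at $p$.

Let $X(K_v)^{\mathrm{fd}}$ denote the projection to $X(K_v)$ of the set of adelic points which survive descent under all finite \'etale torsors. These are the local points of the locally geometric sections of $\pi_1(X)\to G_K$ \cite{HS}. Faltings' theorems do not bound this set.

\begin{corollary}\label{cor}
Let $X$ be a smooth projective variety over any number field $K\subset\C$, such that $X(\C)$ is the quotient of the ball by a torsion-free lattice commensurable with an arithmetic subgroup of $G$. There is a finite extension $L|K$ such that, for all primes $p$ split completely in $L$ and all $v\mid p$, the set $X(K_v)^{\mathrm{fd}}$ is finite outside finitely many proper totally geodesic subvarieties.
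\end{corollary}

\begin{remark}
We do not prove finiteness \emph{on} the totally geodesic subvarieties. Their contribution to the fundamental group is smaller than the error terms in our dimension counts. We also do not treat the non-compact Picard modular varieties of \cite{DR}, and we give no bound for $\cK'$ or $k$.
\end{remark}

\begin{remark}
For projective curves over $\Q$, Kim proved finiteness of the Chabauty--Kim sets under the Bloch--Kato conjecture \cite{Kim09}. It was proved unconditionally for curves with CM Jacobian, and for their covers, in \cite{CK,EH}, and recently for all curves by Zehavi \cite{Zeh}. Dogra \cite{Dog} and Hast \cite{Hast} extended the conditional and CM cases to number fields. In the CM case, \cite[Theorem 1.1]{Dog} gives finiteness at some place above $p$.

The first results in higher dimension are due to Hadian \cite{Had}, in a mixed Tate setting. We know of no earlier finiteness theorem for the Chabauty--Kim sets of projective varieties of higher dimension which neither assumes a rank inequality nor reduces to curves.
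\end{remark}

\begin{remark}
Betts and Stix \cite{BS} proved that $X(K_v)^{\mathrm{fd}}$ is finite for projective hyperbolic curves over fields with no CM subfield, using the period maps of Lawrence and Venkatesh \cite{LV}. That argument needs the Kodaira--Parshin construction. The natural period map of a ball quotient is no substitute, since it is a local isomorphism to $\mathbb P^n$, where a maximal torus has a dense orbit.
\end{remark}

\subsection{Theta series and localisation maps}

As in \cite{Dog}, we take a component $Z$ of the Zariski closure of the Chabauty--Kim set in $\prod_{v|p}X_v$. An unlikely intersection theorem shows that almost all of the local Galois cohomology of the fundamental group of $Z$ comes from global classes. To contradict this we let the level grow at $p$, and prove three things.

First, the fundamental groups of the covers are large. Their holomorphic $1$-forms are theta series \cite{Kaz,Shi,Liu}. The wedge product of two of them is a theta series for a Hermitian plane, so different orthogonal bases of one plane give quadratic relations. Summing over an apartment in a Tits building turns these relations into integrable words of any length $k$, about $b_1^k$ in number. (Products of theta forms are central to \cite{BMM}, and were used in \cite{ST} to find two-step nilpotent quotients of central extensions of these lattices.)

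Second, almost none of the $1$-forms vanish on $Z$, unless $Z$ projects into a proper totally geodesic subvariety. This follows from the boundedness of cusp forms on unitary groups in two variables.

Third, at most about half of the relevant local classes are global. If the Galois representation were its own Tate dual, this would be immediate from reciprocity. It is not, but it lies in the same $p$-adic family as its dual, and a generic depth $k$ behaves like the generic member of the family. The use of Iwasawa theory to choose the depth comes from \cite{CK}, and that of non-commutative Iwasawa algebras from \cite{Zeh}. Our argument needs no bound on $H^2$.

The coordinates of $Z$ at different places may be linked by correspondences, as happens for points defined over a subfield. This is the analogue of the diagonal subvarieties in \cite{Dog}, and it requires a separate analysis.

\subsection{Notation and plan of the paper}

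Section \ref{sec:CK} extracts a dimension inequality from the Chabauty--Kim method. Section \ref{sec:theta} contains the results on theta series, and section \ref{sec:corr} those on correspondences. Section \ref{sec:loc} bounds the localisation map. These are combined in section \ref{sec:proof}.

Throughout, $p$ splits completely in $K$. The letters $v$ and $\sigma$ denote places of $K$ above $p$, and $X_v=X\otimes_KK_v$ is regarded as a variety over $\Q_p$. We write $G_{K,S}$ for the Galois group unramified outside $S$, and $h^1$ for $\dim H^1$. The cyclotomic character $\cyc$ has Hodge--Tate weight $1$.

Let $\A_f$ be the ring of finite adeles of $F$, and put $G'=\mathrm{SU}(V)$. The centres of $G(F)$ and $G(\A_f)$ are denoted $E^1$ and $\A^1$. Let $\cC\subset\A^1$ be the maximal compact subgroup, so that $\cC\cap E^1$ is the group $\mu_E$ of roots of unity. Put $\cO=\cO_F\otimes\Z_p$ and $F_p=F\otimes\Q_p$. Fix a product $\cK^+=\prod_w\cK^+_w\supset\cK$ of maximal compact subgroups. At places $w$ of $F$ split in $E$ we identify $\cK^+_w$ with $\GL_N(\cO_w)$, so that $\cK^+=\cK^{+,p}\times\GL_N(\cO)$.

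A \emph{tame level} is an open normal subgroup $\cL=\prod\cL_w$ of $\cK^{+,p}$ contained in $\cK$. For large $m$ put
\[
\cK_m=\cL\times(1+p^m\Mat_N(\cO)),\qquad M=\#(\cO/p^m).
\]
Implied constants may depend on everything except $m$. Finally, $[x_1,\dots,x_k]$ means $[x_1,[x_2,[\dots,x_k]]]$.

\section{The Chabauty--Kim method}\label{sec:CK}

\subsection{Selmer varieties and descent}

Let $Y/K$ be smooth, projective and geometrically connected. Let $U=U_k(Y)$ be the maximal $k$-step quotient of the $\Q_p$-unipotent completion of $\pi_1(Y_{\overline K})$, with central series quotients $\gr_jU$. Pushing out the fundamental exact sequence gives an extension of $G_K$ by $U(\Q_p)$, and every local point of $Y$ splits it locally.

Define $Y(K\otimes\Q_p)_k$ to be the set of $(y_v)_{v|p}$ which extend to an adelic point whose local splittings are all conjugate to restrictions of one continuous global splitting. With a rational basepoint this is the usual definition \cite[\S3.1]{Dog}. It is functorial in $Y$.

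If the set is non-empty, we use one such global splitting to let $G_K$ act on $U$. Suppose $S$ contains the places above $p$ and those of bad reduction. Then all the splittings in question give classes in $H^1(G_{K,S},U)$. This is a scheme of finite type over $\Q_p$, of dimension at most $\sum_jh^1(G_{K,S},\gr_jU)$ \cite[Proposition 2]{Kim05}.

By the theorems of Chevalley--Weil and Hermite, only finitely many covers of $X$ of a given level have adelic points. A locally geometric section of $X$ lifts to a locally geometric section of a cover of each level. Hence
\begin{equation}\label{fd}
X(K_v)^{\mathrm{fd}}\subset X(K_v)_{\cK',k}.
\end{equation}

\subsection{Unlikely intersections}

Assume that the Albanese variety of $Y$ has potentially good reduction everywhere. Then, by weights, no subquotient of a $\gr_jU$ has local Galois invariants. We use three known results.

\begin{enumerate}
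\item[(a)] For a $G_{\Q_p}$-stable subquotient $R$ of $\prod_vU_k(Y_v)$, the Bloch--Kato exponential $F^0\backslash R^{\dR}\to H^1(G_{\Q_p},R)$ is an injective morphism of schemes. It is functorial in $R$, and its image is denoted $H^1_e(R)$. See \cite{Kim09}, and \cite{BL} for arbitrary reduction.
\item[(b)] On a small polydisc about a basepoint in a smooth $\Q_p$-variety, the unipotent Kummer map is the exponential of the de Rham period map, which compares the horizontal path with the Hodge filtration. This is the comparison theorem \cite[Theorem 1.4]{Bet} together with Shimizu's theorem that parallel transport identifies $D_{\mathrm{pst}}$ of nearby fibres (\cite{Shz}, see also \cite[\S3]{BS}).
\item[(c)] Let $\mathcal P\to Z$ be a flat principal bundle under a unipotent group $R$, with differential Galois group $R$. If an irreducible formal germ in a horizontal leaf has Zariski dense image in $Z$, then its Zariski closure in $\mathcal P$ has codimension at most $\dim Z$. This follows from the Ax--Schanuel theorem \cite[Theorem A]{BCFN}; compare \cite[Proposition 4.1]{Dog}, and see \cite{Dog2} for its use over $p$-adic fields.
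\end{enumerate}

The next proposition is a variant of \cite[Proposition 4.2 and Lemma 5.4]{Dog}.

\begin{proposition}\label{CKineq}
Let $Z/\Q_p$ be smooth, projective and geometrically connected, with a morphism to $\prod_vY_v$. Suppose that a Zariski dense subset of $Z(\Q_p)$ maps into $Y(K\otimes\Q_p)_k$. Let $U_Z$ be the image of $U_k(Z)$ in $\prod_vU$, and put $C_Z=U_Z\cap\bigoplus_v\gr_kU$. Then
\[
\codim_{H^1_e(C_Z)}\bigl(H^1_e(C_Z)\cap\loc_pH^1(G_{K,S},\gr_kU)\bigr)\leq\dim Z+\sum_{j<k}h^1(G_{K,S},\gr_jU).
\]
\end{proposition}

\begin{proof}
Write $J$ for the intersection. By compactness, some closed polydisc as in (b) contains a Zariski dense set $\Sigma$ of the given points. Take its centre as local basepoint. This changes the local cohomology schemes by twisting isomorphisms.

Let $\mathcal V\subset F^0\backslash U_Z^{\dR}$ be the Zariski closure of the periods of $\Sigma$. Its preimage in the polydisc has finitely many irreducible analytic components, and one of them is Zariski dense in $Z$. The bundle of de Rham paths maps smoothly onto $F^0\backslash U_Z^{\dR}$, and the horizontal lift of this component lies over $\mathcal V$. Applying (c) to its germ at a smooth point gives
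\[
\dim\mathcal V\geq\dim(F^0\backslash U_Z^{\dR})-\dim Z\geq\dim H^1_e(C_Z)-\dim Z.
\]

Now consider the scheme of pairs $(c,u)\in H^1(G_{K,S},U)\times F^0\backslash U_Z^{\dR}$ with $\loc_pc=\exp u$. The closure of its second projection contains $\mathcal V$. Suppose $(c,u)$ and $(c',u')$ have the same image in $H^1(G_{K,S},U/\gr_kU)$. Then $c'=c\cdot t$ with $t\in H^1(G_{K,S},\gr_kU)$, and by (a) we have $u'=u\tau$ with $\tau\in C_Z^{\dR}$. The local cohomology of $\gr_kU$ acts freely on that of $U$, so $\loc_pt=\exp\tau$ lies in $J$. Hence $\dim\mathcal V\leq\dim H^1(G_{K,S},U/\gr_kU)+\dim J$.
\end{proof}

\section{Theta series and the fundamental group}\label{sec:theta}

\subsection{The first cohomology}

Fix a connected component $\hX$ of $\varprojlim\Sh_{\cK',\Qb}$ above $X$. Let $\cA$ be its stabiliser in $G(\A_f)/E^1\times G_E$, with all actions written on the left. Let $\Pi\subset\cA$ be the compact subgroup of pairs $(g,\gamma)$ with $g\in\cK^+/\mu_E$. For a tame level $\cL$, let $Y_m$ be the image of $\hX$ in $\Sh_{\cK_m,\Qb}$. The group $\Pi$ acts on $Y_m$.

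Let $\cH$ be the direct limit of the groups $H^1(-,\C)$ over the finite levels of $\hX$. We give it the $L^2$-norm, with all volumes normalised to be $1$. After choosing an isomorphism of coefficient fields $\C\simeq\Qb_p$, it carries an action of $\cA$.

Let $\cE$ be the set of $e\in E^\times$ with $\bar e=-e$, modulo norms from $E^\times$. Such an $e$ gives a symplectic form $\Tr(e(\,,))$ on $V$. Let $\cS_e$ be the finite part of the corresponding Weil representation, with $G(\A_f)$ acting through a conjugate symplectic Hecke character $\lambda$ of weight one. We fix one such $\lambda$ for each CM type, and use the one whose type is given by the signs of $e$, with the conventions of \cite{Liu}. For a character $\chi$ of $\A^1/E^1$, let $\omega_{e,\chi}$ be the largest quotient of $\cS_e$ with central character $\chi$.

\begin{theorem}[Liu, Li]\label{liu}
Theta series define $G'(\A_f)$-equivariant maps $\theta_e:\cS_e\to\cH$, with images $\cH_e$, satisfying the following.
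\begin{enumerate}
\item We have $\cH=\bigoplus_{e\in\cE}\cH_e$ and $\cH_e=\bigoplus_\chi\omega_{e,\chi}$. The $\omega_{e,\chi}$ are irreducible and pairwise non-isomorphic under $G'(\A_f)$. Each $\cH_e$ has type $(1,0)$ or $(0,1)$, according to the sign of $e$ in $\C$. The same decomposition is given by theta series on each Galois conjugate of $\hX$, which is uniformised by a Hermitian space with the same finite completions as $V$.
\item For $(g,\gamma)\in\cA$ we have $(g,\gamma)\theta_e(\phi)=\psi(\gamma)^{-1}\theta_e(g\phi)$. Here $\psi$ is the $p$-adic character attached to $\lambda$, and $\psi\psi^c=\cyc$. As the isomorphism $\C\simeq\Qb_p$ varies, $\psi$ runs through the characters in the Tate module of a CM abelian variety over $E$. The Albanese varieties in the tower have complex multiplication.
\item For $\phi=\otimes\phi_w$, the $\chi$-component of $\theta_e(\phi)$ has squared norm
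\[
c_e\prod_w\int_{E_w^1}\langle z\phi_w,\phi_w\rangle\overline{\chi_w(z)}\,dz,\qquad c_e>0.
\]
\end{enumerate}
\end{theorem}

For the whole Shimura variety, (1) and (2) are \cite[Theorem 1.1, Proposition 4.13 and its proof, Appendix C]{Liu}, with a sum over all $\lambda$. Two characters of the same infinity type give summands which differ by a character of the determinant, and hence give the same classes on $\hX$. Since $N\geq3$, the representation of $G(\A_f)$ determines $(\lambda,e,\chi)$ \cite[Lemma D.1]{Liu}. By Clifford theory the remaining summands stay irreducible and distinct on $G'(\A_f)$, so restriction to $\hX$ is an isometry on their sum. Part (3) is then the Rallis inner product formula \cite{Li}.

The element $g$ permutes the connected components through $\det g$. If $\gamma$ is represented by an idele $z$, it permutes them through $(z/\bar z)^{\pm1}$. Regarding $\psi$ as an idele class character, we get
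\begin{equation}\label{anticyc}
\eta(g,\gamma):=\psi(\gamma)^2\cyc(\gamma)^{-1}=\psi(z/\bar z)=\psi(\det g)^{\pm1}\qquad\text{for }(g,\gamma)\in\cA.
\end{equation}

At a split place $w$, the Weil representation is the space of Schwartz functions on $F_w^N$. The group $\GL_N(F_w)$ acts by linear substitutions, twisted by a character of the determinant so that the action is unitary. Let $P_m$ be the set of primitive vectors in $(\cO/p^m)^N$. We view functions on $P_m$ as Schwartz functions on $F_p^N$, and write $\C[P_m]$ for this subspace.

For a tame level $\cL$, define $\Phi_e=\bigotimes_{w\nmid p}\Phi_{e,w}$ as follows.
\begin{itemize}
\item If $w$ is not split, $\Phi_{e,w}$ is the space of vectors fixed by $\cL_w\cap G'$.
\item If $w$ is split and $\cL_w=\cK_w^+$, it is spanned by the indicator function of $\cO_w^N$.
\item At the other split places, it consists of the $(\cL_w\cap G')$-invariant functions supported on primitive vectors.
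\end{itemize}

\begin{lemma}\label{section}
The space $\Phi_e$ is finite dimensional, and is zero for almost all $e$. Moreover:
\begin{enumerate}
\item The $\chi|_\cC$-eigenspace of $\Phi_e\otimes\C[P_m]$ maps bijectively onto $\omega_{e,\chi}\cap H^1(Y_m)$. Norms change by a factor bounded above and below independently of $\chi$ and $m$.
\item The map $\theta_e$ is injective on $(\Phi_e\otimes\C[P_m])^{\mu_E}$.
\item There are finite dimensional spaces $\Phi'_e$ of $(\cL\cap G')$-fixed vectors, almost all zero, such that $\bigoplus_e\Phi'_e\otimes\C[P_m]\to H^1(Y_m)$ has an $\SL_N(\cO)$-equivariant section of norm $O(1)$. In particular $b_1(Y_m)=O(M^N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ be non-split and let $x\in V_w$ be isotropic. The Heisenberg translations by $E_wx$ commute, and their spectrum is parametrised by $y\in E_w$. The transvection along $x$ with parameter $t$ acts through the additive character of $ety\bar y$. So a vector fixed by an open subgroup of $G'(F_w)$ is supported on a bounded set of $y$. It is therefore fixed by a lattice of translations in $E_wx$, depending only on the subgroup. Isotropic vectors span $V_w$, so the fixed space is finite dimensional.

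At a good inert place with hyperspecial level, the lattice of translations obtained in this way is self-dual if $e$ has even valuation. Otherwise it strictly contains its dual. The fixed space is accordingly a line or zero. This proves the first assertion.

For (1), the group $E_w^1$ is compact at non-split places, so there is nothing to check there. At split places, the local factor of $\omega_{e,\chi}$ is a space of homogeneous functions on $F_w^N-\{0\}$, and these are determined by their values on primitive vectors. For eigenfunctions supported on primitive vectors, the local integral in Theorem \ref{liu}(3) is $\|\phi_w\|^2$. At the remaining split places it is
\[
(1-q_w^{-N})\,|1-\alpha_wq_w^{-N/2}|^{-2},\qquad|\alpha_w|=1.
\]
Since $N\geq3$, the product is bounded above and below. Part (2) follows, because every character of $\cC/\mu_E$ extends to some $\chi$.

For (3), choose representatives $t_1,\dots,t_b$ of $\A^1/E^1\cC$ which are trivial at $p$, and put $\Phi'_e=\sum t_j\Phi_e$. For $\phi$ as in (1), the $\chi$-component of $\theta_e(\phi)$ is $\theta_e(b^{-1}\sum_j\overline{\chi(t_j)}t_j\phi)$. This defines the section on each $\omega_{e,\chi}$. Only $b$ characters share a restriction to $\cC$, and different restrictions give orthogonal images, so the section is bounded.
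\end{proof}

\subsection{Restriction to subvarieties}

\begin{proposition}\label{restriction}
Let $Z$ be a smooth connected projective complex variety with a map to $X_\C$, such that the image of $\pi_1(Z)$ in $\SL_N(\cO)$ has open closure. Let $Z_m$ be a component of the pullback of $Y_m$. Then the kernel of $H^1(Y_m)\to H^1(Z_m)$ has dimension $O(M)$.
\end{proposition}

\begin{proof}
By the Lefschetz theorem we may assume that $Z$ is a curve. The components are permuted by deck transformations, so we may choose them compatibly. Choose $a$ such that $\pi_1(Z_a)$ is dense in $H=\ker(\SL_N(\cO)\to\SL_N(\cO/p^a))$. For $m\geq a$, the space of holomorphic forms vanishing on $Z_m$ is $H$-stable. Let $\omega_1,\dots,\omega_r$ be an orthonormal basis of it. The form $\Omega=i\sum\omega_j\wedge\overline\omega_j$ descends to $Y_a$ and has integral zero over $Z_a$.

Let $\kappa$ be the invariant K\"ahler form. Write the harmonic Poincar\'e dual of $Z_a$ as $c\kappa^{n-1}+\alpha$, with $c>0$ and $\int\kappa\wedge\alpha=0$. The first term pairs with $\Omega$ to give a positive constant times $r$. Hence
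\begin{equation}\label{lower}
r\ll\Bigl|\int_{Y_a}\Omega\wedge\alpha\Bigr|.
\end{equation}

Apply the section of Lemma \ref{section}(3) to both factors of $\sum\omega_j\otimes\overline\omega_j$. The integral in \eqref{lower} becomes a sum, over finitely many pairs $(e,e')$, of terms
\[
\ell(\varphi)=i\int_{Y_a}(\theta_e\wedge\overline{\theta}_{e'})(\varphi)\wedge\alpha.
\]
Here $\varphi\in\Phi'_e\otimes\overline{\Phi'_{e'}}\otimes\C[P_m\times P_m]$ is $H$-invariant and $\|\varphi\|\ll\sqrt r$.

The space $\cS_e\otimes\overline{\cS_{e'}}$ is the Weil representation for $V$ and the skew-Hermitian plane $W=\langle e,-e'\rangle$. For fixed $\varphi$, the function $g\mapsto\ell(g\varphi)$ is a theta lift of $\alpha$ to $\mathrm U(W)$. We claim that it is bounded. If $W$ is anisotropic, the adelic quotient is compact. If $W$ is split, use the model on Schwartz functions on $V$. As $V$ is anisotropic, only the zero vector contributes to the constant term. It contributes an invariant $(1,1)$-form, that is, a multiple of $\kappa$, and this pairs to zero with $\alpha$. So the lift is cuspidal, and the claim follows.

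At $p$, the group $\mathrm U(W)$ is $\GL_2(F_p)$, acting unitarily by linear substitutions on functions on $F_p^N\times F_p^N$. We describe the $H$-orbits on $P_m\times P_m$, one factor $\Z_p$ of $\cO$ at a time. Every pair can be written as $(x,ux+p^jx')$, where $0\leq j\leq m$, $0\leq u<p^j$, and $x,x'$ are part of a basis. Since $N\geq3$, its orbit is
\[
\{(x_1,ux_1+p^jx_2):\ x_1\equiv x\bmod p^a,\ \ x_2\equiv x'\bmod p^{\min(a,m-j)}\}.
\]
So there are $O(M)$ orbits in all, and each is a $\GL_2(F_p)$-translate of a member of a finite list of sets independent of $m$.

By the claim, $|\ell(\varphi^p\otimes1_O)|\ll\|\varphi^p\|\,\|1_O\|$ for every orbit $O$ and every $\varphi^p\in\Phi'_e\otimes\overline{\Phi'_{e'}}$. Cauchy--Schwarz now gives $|\ell(\varphi)|\ll\sqrt{Mr}$, and \eqref{lower} gives $r\ll M$.
\end{proof}

\subsection{Graded pieces of the fundamental group}\label{subsec:graded}

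Fix $e$ with $\cH_e$ of type $(1,0)$, and let $\psi$ be its character. For a tame level $\cL_0$, put $\Phi=\Phi_e$ and let $Q^p$ be the image of $\cK^{+,p}$ in $\GL(\Phi)$.

As $\cL_0$ shrinks, the subgroup of $\cK^{+,p}$ acting on $\Phi$ by scalars shrinks to $\{1\}$. This is clear at split places. At the others, an element acting by a scalar on the whole Weil representation centralises the Heisenberg group, and so is trivial. By compactness we may fix $\cL_0$ so small that this subgroup fixes a non-zero vector of $\Phi$ and is killed by $\psi\circ\det$. Then $Q^p$ contains no scalar other than $1$. By \eqref{anticyc}, the character $\eta$ of $\Pi$ factors through the compact $p$-adic Lie group
\[
Q=(Q^p\times\GL_N(\cO))/\mu_E.
\]

Let $Q_m$ be the quotient of $Q$ by $1+p^m\Mat_N(\cO)$, and let $R_m$ be the regular representation of $Q_m$. Put
\[
B_m=\theta_e\bigl((\Phi\otimes\C[P_m])^{\mu_E}\bigr),\qquad h=\dim B_m\asymp M^N.
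\]
For large $m$, the group $\Pi$ acts on $\psi\otimes B_m$ through $Q_m$.

\begin{lemma}\label{free}
Let $k$ be sufficiently large, and $m$ sufficiently large in terms of $k$. Then the degree $k$ part $\Lie_k(B_m^*)$ of the free Lie algebra on $B_m^*$ contains a $\Pi$-submodule $T\simeq(\psi^k\otimes R_m)^{\oplus r}$ with $\dim T\geq h^k/2k$.
\end{lemma}

\begin{proof}
By Lemma \ref{section}(2), $(\psi\otimes B_m)^{\otimes k}$ is the space of sections of a $Q_m\times S_k$-equivariant bundle on $(P_m/\mu_E)^k$ with fibre $\Phi^{\otimes k}$.

The proportion of tuples which generate $\cO^N$ tends to $1$ as $k$ grows. Modulo $\GL_N(\cO)$, such tuples are points of a Grassmannian. The finite group $(\mu_E^k\rtimes S_k)/\mu_E$ acts faithfully on this Grassmannian, so its fixed loci have measure zero. Hence, for $k$ and then $m$ large, at least $3/4$ of the points of $(P_m/\mu_E)^k$ have stabiliser exactly $Q^p$.

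Since $Q^p$ has no non-trivial scalars, the normalised character of $\Phi^{\otimes k}$ tends to $0$ away from the identity. So for large $k$ it contains a free $Q^p$-module of at least $3/4$ of its dimension. It follows that $(\psi\otimes B_m)^{\otimes k}$, and hence its dual, contains a free $Q_m\times S_k$-module of dimension at least $h^k/2$. Now apply the Dynkin idempotent, which projects onto Lie elements and has rank $(k-1)!$ on the regular representation of $S_k$.
\end{proof}

We say that a homology class is \emph{supported on} $\cE_0\subset\cE$ if it kills $\cH_{e'}$ for all $e'\notin\cE_0$. We write $\bar x$ for the restriction of a homology class $x$ to $B_m$.

\begin{proposition}\label{apartment}
Let $k\geq1$, and let $\cE_0\subset\cE$ be a finite set containing $e$. There is a tame level $\cL\subset\cL_0$ and, for all large $m$, a $\Pi$-equivariant map
\[
\xi:\gr_kU_k(Y_m)\otimes\Qb_p\to(B_m^*)^{\otimes k}
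\]
such that $\xi([x_1,\dots,x_k])=[\bar x_1,\dots,\bar x_k]$ whenever the $x_i\in H_1(Y_m)$ are supported on $\cE_0$.
\end{proposition}

\begin{proof}
\emph{Quadratic relations.} For a totally positive definite Hermitian space $W$, let $\cS_e(W)$ be the finite Weil representation attached to $V\otimes W$, $e$ and $\lambda^{\dim W}$. We realise it as the multiplicity space of the archimedean Fock model in the functions on the adelic Heisenberg nilmanifold. Multiplication of functions gives associative isomorphisms
\[
\cS_e(W')\otimes\cS_e(W'')\simeq\cS_e(W'\perp W''),
\]
under which theta series multiply. They are $G(\A_f)$-equivariant by the seesaw property of the splittings \cite[Appendix]{HKS}.

Let $v_1,\dots,v_n$ be an orthonormal basis of the positive part of $V\otimes_E\C$, and let $dz_1,\dots,dz_n$ be the corresponding cotangent vectors at the centre of the ball. For non-zero $u\in W$, the theta map $\theta_u:\cS_e(Eu)\to\cH_{e(u,u)}$ is defined by the Fock vector
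\[
f(u)=\sum_j(v_j\otimes u)\,dz_j
\]
at the given archimedean place, and by the vacuum at the others \cite[\S3]{BMM}. The Fock variables $v_j\otimes u$ commute, so $f(u)\wedge f(u')$ is an alternating function of $(u,u')$. Therefore, for an orthogonal basis $u,u'$ of a plane $W'$, the map $\theta_u\wedge\theta_{u'}$ from $\cS_e(W')$ to $2$-forms depends only on $u\wedge u'$, and changes sign with it.

\emph{Integrable words.} Take $W=E^k$ with orthonormal basis $u_1,\dots,u_k$, and a second basis $b_i=u_i+\sum_{j<i}a_{ij}u_j$. For $s\in S_k$, let $u^s_i$ be the projection of $b_{s(i)}$ orthogonal to $b_{s(1)},\dots,b_{s(i-1)}$. Define
\[
\Xi=\sum_{s\in S_k}\theta_{u^s_1}\otimes\dots\otimes\theta_{u^s_k}:\ \cS_e(W)\to\cH^{\otimes k}.
\]
Replacing $s$ by $s\circ(i\ i+1)$ changes only the vectors in positions $i$ and $i+1$, and it negates their wedge product. So the image of $\Xi$ is killed by the cup product in any two adjacent positions.

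The graded Lie algebra of the fundamental group of a smooth projective variety is the free Lie algebra on $H_1$ modulo the ideal generated by the image of $H_2$ \cite{DGMS}. Hence each tensor in the image of $\Xi$ is a linear form on $\gr_kU_k$ of any cover on which its factors are defined.

\emph{The choice of the $a_{ij}$.} For $J\subset\{1,\dots,k\}$, let $d_J$ be the Gram determinant of $(b_j)_{j\in J}$. If $J$ is not an initial segment, pick $j<i$ with $i\in J$ and $j\notin J$. When all the other coefficients vanish, $d_J=1+a_{ij}\bar a_{ij}$. This can be given valuation one at any prescribed inert place $w_J$.

Take the $w_J$ distinct, and such that all members of $\cE_0$ have even valuation at them. By weak approximation we can choose the $a_{ij}\in E$ so that each such $d_J$ has valuation one at $w_J$, and so that $a_{ij}\equiv0\bmod p$. The product of the first $i$ norms $(u^s_j,u^s_j)$ is $d_{\{s(1),\dots,s(i)\}}$. So for each $s\neq1$ some $e(u^s_i,u^s_i)$ lies outside $\cE_0$. For $s=1$ we have $u^s_i=u_i$.

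\emph{Conclusion.} Use the basis $(u_i)$ and Lemma \ref{section}(2) to embed $B_m^{\otimes k}$ in $\cS_e(W)$. By Theorem \ref{liu}(2), the restriction of $\Xi$ to it is $\Pi$-equivariant. At $p$, each change of basis is a linear substitution congruent to a permutation, so it preserves $\C[P_m^k]$. Away from $p$, only the fixed finite dimensional space $\Phi^{\otimes k}$ is involved. So all the factors lie in $H^1(Y_m)$, for a tame level independent of $m$.

Let $\xi$ be the transpose map. On words in classes supported on $\cE_0$, only the term $s=1$ survives, and that term is the inclusion of $B_m^{\otimes k}$.
\end{proof}

\section{Correspondences between conjugates}\label{sec:corr}

For each $\sigma\mid p$, fix an embedding $\tilde\sigma:\Qb\to\Qb_p$ inducing it, and let $\hX_\sigma$ be the base change of $\hX$. Its first \'etale cohomology is identified with $\cH$. Fix $v\mid p$. For geometric purposes, we identify $\Qb_p$ with $\C$ so that $\tilde v$ is the inclusion. This has nothing to do with the choice made for coefficients. Then $X_\sigma$ is uniformised by a Hermitian space $V_\sigma$, and we write $G'_\sigma=\mathrm{Res}_{F|\Q}\mathrm{SU}(V_\sigma)$.

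Let $Z$ be a smooth connected projective variety over $\Qb_p$ with a map to $\prod_\sigma X_\sigma$. Assume that its image in $X_v$ has positive dimension and lies in no proper totally geodesic subvariety. Let $\widehat Z$ be a connected component of the pullback of $\prod_\sigma\hX_\sigma$. For a tame level, let $Z_m$ be its image in the pullback of $\prod_\sigma Y_{m,\sigma}$.

\begin{lemma}\label{monodromy}
There is a set $I\ni v$ of places above $p$ with the following properties.
\begin{enumerate}
\item For $\sigma\in I$ there is a unique isomorphism $\iota_\sigma:\hX_v\to\hX_\sigma$ compatible with the maps from $\widehat Z$. Up to translation, it is induced by a $\Q$-isomorphism $G'_v\simeq G'_\sigma$.
\item Given a tame level, there are a smaller one, with covers $Y'_m$, and a constant $c$, such that the $\iota_\sigma$ induce maps $Y'_{m+c,v}\to Y_{m,\sigma}$. For all $x$ in a subspace of $H_1(Y'_{m+c})$ of codimension $O(M)$, the vector $(\iota_\sigma x)_{\sigma\in I}$, extended by zero, lies in the image of
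\[
H_1(Z_m)\to\bigoplus_{\sigma|p}H_1(Y_m).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf H\subset\prod G'_\sigma$ be the connected algebraic monodromy group of $Z$. It is semisimple, and the smallest totally geodesic subvariety containing the image of $Z$ is uniformised by an orbit of $\mathbf H(\mathbb R)$ \cite{And,Moo}. By hypothesis, $\mathbf H$ surjects onto $G'_v$.

Let $\mathbf H_0$ be the almost $\Q$-simple factor which does so, and let $I$ be the set of $\sigma$ for which $\mathbf H_0\to G'_\sigma$ is non-trivial. For $\sigma\in I$ this map is an isogeny, by dimension, so the other factors of $\mathbf H$ map trivially to $G'_\sigma$. The orbit therefore projects to the graph of a holomorphic isometry between the balls at $v$ and $\sigma$, which comes from a $\Q$-isomorphism of groups. This gives $\iota_\sigma$. It is unique because the equaliser of two \'etale maps of ball quotients is totally geodesic.

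A $\Q$-isomorphism changes $p$-power levels by a bounded amount, which gives the first assertion of (2). The $p$-adic closure of the monodromy has Lie algebra an ideal of $\Lie\mathbf H_{\Q_p}$. By Zariski density it misses no simple factor, so the closure is open.

Consequently a fixed open subgroup $H$ of $\mathbf H_0(\Q_p)$ acts by deck transformations on all the covers $Z'_{m+c}$. It acts trivially on the coordinates outside $I$, and through an open subgroup of $\SL_N(\cO)$ at $v$. For $z\in H_1(Z'_{m+c})$ and $g\in H$, the image of $gz-z$ has the form required in (2). The resulting classes $x$ span a subspace of codimension at most
\[
\dim\mathrm{coker}\bigl(H_1(Z'_{m+c})\to H_1(Y'_{m+c})\bigr)+\dim H_1(Y'_{m+c})^H.
\]
The first term is $O(M)$ by Proposition \ref{restriction}, and the second is bounded.
\end{proof}

Finite \'etale maps of ball quotients are rigid, so $\iota_\sigma$ is defined over the algebraic numbers. We regard it as an automorphism of the scheme $\hX$, semilinear with respect to $\tilde\sigma^{-1}\tilde v$. In particular it acts on $\cH$, and we may ask whether it belongs to $\cA$ or to $\Pi$.

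\begin{lemma}\label{permute}
Each $\iota_\sigma$ permutes the summands $\cH_e$; write $\iota_\sigma\cH_e=\cH_{\iota_\sigma e}$. There is an $e$ with $\cH_e$ of type $(1,0)$ such that $\iota_\sigma e\neq e$ whenever $\iota_\sigma\notin\cA$.
\end{lemma}

\begin{proof}
A $\Q$-isomorphism $G'_v\simeq G'_\sigma$ is induced by an automorphism $\alpha$ of $E$ and an $\alpha$-semilinear map $f:V_v\to V_\sigma$ with $(fx,fy)=\nu\,\alpha((x,y))$ \cite[\S26]{KMRT}. The signatures force $\nu$ to be totally positive. By transport of structure in the theta series, $\iota_\sigma e=\alpha(e)/\nu$.

Suppose $\alpha=1$ and $\nu$ is a norm. Then we may take $f$ to be an isometry, so $v$ and $\sigma$ induce the same embedding of $F$. They induce the same embedding of $E$ because the map of balls is holomorphic. Thus $\hX_v$ and $\hX_\sigma$ are components of the same complex Shimura variety, and $\iota_\sigma$ is translation by an element of $G(\A_f)$. Hence $\iota_\sigma\in\cA$.

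If $\alpha=1$ and $\nu$ is not a norm, or if $\alpha$ is complex conjugation, then $\iota_\sigma$ fixes no $e$. For the remaining $\alpha$, choose an inert place $w$ of degree one over $\Q$, above a rational prime which is unramified in $E$ and prime to all the $\nu$. Take $e$ of the required sign, with odd valuation at $w$ and valuation zero at the other places above that prime.
\end{proof}

Fix such an $e$, and let $B_m$ be as in section \ref{subsec:graded}.

\begin{lemma}\label{separate}
There is a $\delta>0$ such that, for large $m$ and all $\sigma\in I$ with $\iota_\sigma\notin\Pi$,
\[
\dim(B_m\cap\iota_\sigma^{-1}B_m)\leq(1-\delta)h.
\]
\end{lemma}

\begin{proof}
If $\iota_\sigma\notin\cA$, the intersection is zero. Otherwise it is $B_m\cap gB_m$ for some $g\in G(\A_f)$ outside $E^1\cK^+$. We may work in one eigenspace of $\cC$ at a time. By Lemma \ref{section}(1), that eigenspace of $B_m$ injects into each $\omega_{e,\chi}$ with $\chi$ extending the given character. Its image is a tensor product of local subspaces.

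Suppose first that $g\in t\cK^+$ with $t\in\A^1$. Then $t\notin E^1\cC$, so $\chi(t)$ takes at least two values on these $\chi$. An equality $\theta_e(\phi)=t\theta_e(\phi')$ gives $\phi=\chi(t)\phi'$ for each of them. So the intersection is zero.

Otherwise $g_w\notin E_w^1\cK_w^+$ for some $w$, and it suffices to treat the local factor at $w$.

If $w\nmid p$, the local subspace is non-zero and of bounded dimension. Its stabiliser contains $E^1_w\cK_w^+$ and is compact modulo the centre, by decay of matrix coefficients. By maximality the stabiliser equals $E^1_w\cK_w^+$. So $g_w$ moves the subspace, and the intersection loses a proportion at least $1/\dim\Phi$.

If $w\mid p$, the local subspace consists of the sections of a line bundle on $\mathbb P^{N-1}(\Z/p^m)$. By the Cartan decomposition, the intersection is fixed by a $\GL_N(\Z_p)$-conjugate of the elementary matrix $1+p^{m-1}E_{12}$. This moves at least half of the points, so its fixed space has at most $3/4$ of the dimension.
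\end{proof}

\section{Localisation maps in Galois cohomology}\label{sec:loc}

Let $s:G_K\to\Pi$ be a continuous homomorphism lifting $G_K\subset G_E$. Assume that $\psi$ and the composite $G_K\to Q$ are unramified outside a finite set $S$ containing the places above $p$. Define $s_\sigma:G_{\Q_p}\to\Pi$ by $s_\sigma(\tau)=s(\tilde\sigma^{-1}\tau\tilde\sigma)$.

Suppose we are given a set $I_0\ni v$ of places above $p$, and elements $\iota_\sigma\in\Pi$ lying over $\tilde\sigma^{-1}\tilde v$, such that $\iota_v=1$ and
\begin{equation}\label{conj}
s_\sigma=\iota_\sigma s_v\iota_\sigma^{-1}\qquad(\sigma\in I_0).
\end{equation}
For a representation $A$ of $\Pi$, this gives a diagonal map
\[
\Delta:H^1(K_v,A)\to\bigoplus_{w\in S}H^1(K_w,A),\qquad u\mapsto(\iota_\sigma u)_{\sigma\in I_0},
\]
whose other components are zero. Put
\[
\beta(A)=\frac{\dim\Delta^{-1}\bigl(\loc_SH^1(G_{K,S},A)\bigr)}{\dim A}.
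\]

\begin{proposition}\label{half}
There is an $a\geq1$ such that, for all sufficiently large $k\equiv1\bmod a$,
\[
\lim_{m\to\infty}\beta(\psi^k\otimes R_m)\leq\tfrac12.
\]
\end{proposition}

\begin{proof}
\emph{Reciprocity.} Let $A=\psi^k\otimes R_m$ with $k\geq3$. By weights and the local Euler characteristic formula, $h^1(K_v,A)=\dim A$. Let $u\in H^1(K_v,A)$ and $u'\in H^1(K_v,A^*(1))$. The element $\iota_\sigma$ acts on roots of unity by $\tilde\sigma^{-1}\tilde v$, so it carries the invariant map at $v$ to the one at $\sigma$. The sum of the local Tate pairings of $\Delta u$ and $\Delta u'$ is therefore $\#I_0\cdot\langle u,u'\rangle_v$.

If both diagonals are global, this sum vanishes. The local pairing is perfect, and $A^*(1)=\eta^{-1}\psi^{2-k}\otimes R_m$. Hence
\begin{equation}\label{isotropy}
\beta(\psi^k\otimes R_m)+\beta(\eta^{-1}\psi^{2-k}\otimes R_m)\leq1.
\end{equation}
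We show that the two terms have the same limit.

\emph{The family.} Let $\mathfrak o$ be the ring of integers of a finite extension of $\Q_p$ containing the values of $\psi$, and put $\Lambda=\mathfrak o[\![Q]\!]$. Choose $a_0$ with $\psi^{a_0}\equiv1\bmod p^2$, and put $a=pa_0$. Let $x\in\Pi$ act on $\Lambda[\![t]\!]$ by left multiplication by
\[
\psi(x)\exp\bigl(t\log\psi(x)^{a_0}\bigr)[x].
\]
For any integer $j\equiv1\bmod a$, setting $t=(j-1)/a_0$ gives $\psi^j\otimes\Lambda$.

The complexes $R\Gamma(K_v,\Lambda[\![t]\!])$ and $R\Gamma_c(G_{K,S},\Lambda[\![t]\!])$ are perfect, and their formation commutes with change of coefficients \cite[Proposition 1.6.5]{FK}. The diagonal gives a morphism from the first to the shift of the second. The numerator of $\beta$ is the dimension of the kernel of the induced map $H^1\to H^2_c$.

For a map of complexes $f:C\to D$ over a field, the rank of $H^1(f)$ is
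\[
\mathrm{rank}\begin{pmatrix}d^1_C&0\\ f^1&d^0_D\end{pmatrix}-\mathrm{rank}\,d^1_C-\mathrm{rank}\,d_D^0.
\]
So the numerator is a fixed integer combination of the ranks of the specialisations of finitely many fixed matrices over $\Lambda[\![t]\!]$. We regard these as matrices over $\Lambda_0[\![t]\!]$, where $\Lambda_0$ is the Iwasawa algebra of the uniform subgroup $1+p^2\Mat_N(\cO)$. Both $\Lambda_0$ and $\Lambda_0[\![t]\!]$ are Noetherian domains, so they have skew fields of fractions.

\emph{Specialisation.} Three observations finish the proof.

First, a matrix over $\Lambda_0[\![t]\!]$ keeps its rank at all but finitely many values $t\in p\Z_p$. Indeed, it can be diagonalised by elementary operations and multiplications by non-zero elements. By the Weierstrass preparation theorem, a non-zero element vanishes at only finitely many values of $t$.

Second, since $\eta$ is a character of $Q$, twisting by $\eta^{-1}$ is induced by an automorphism of $\Lambda$ which preserves $\Lambda_0$. This does not change ranks.

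Third, the rank of a matrix over $\Lambda_0$ is the limit of its ranks on the regular representations of the congruence quotients, divided by their orders. This is Harris's theorem; see \cite[\S2]{BLLS}.

Since $k\equiv2-k\equiv1\bmod a$, both terms of \eqref{isotropy} tend to the same generic value once $k$ is large.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Choice of a tower}

Choose a cofinal decreasing sequence $\cK^{(i)}$ of open normal subgroups of $\cK$. The Zariski closures of the sets $X(K\otimes\Q_p)_{\cK^{(i)},i}$ in $\prod_\sigma X_\sigma$ decrease, so they are eventually constant. It is enough to show that each irreducible component of the limit projects, in every $X_v$, to a point or into a proper totally geodesic subvariety.

Suppose that some component fails this at $v$, and let $Z$ be a resolution of it. For each $i$, consider the pairs consisting of
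\begin{itemize}
\item a cover $Y$ of level $\cK^{(i)}$, together with its twisting homomorphism;
\item a connected component of the pullback of $\prod Y_\sigma$ to $Z$, in which the $\Q_p$-points mapping to $Y(K\otimes\Q_p)_i$ are Zariski dense.
\end{itemize}
These form an inverse system of non-empty finite sets. An element of the inverse limit gives a component $\hX$, a homomorphism $s:G_K\to\Pi$, and a connected component $\widehat Z$ stable under $G_{\Q_p}$.

From now on all the covers $Y_m$ carry the $K$-structure defined by $s$. For every tame level, every $m$ and every $k$, Proposition \ref{CKineq} applies to $Z_m\to\prod_\sigma Y_{m,\sigma}$.

For a fixed tame level, the covers $Y_m\to X$ are geometrically Galois, their degrees involve only finitely many primes, and they have points everywhere locally. By Grothendieck's specialisation theorem, they have good reduction outside a finite set independent of $m$.

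\subsection{Choice of the depth}

Let $I$ and the $\iota_\sigma$ be given by Lemma \ref{monodromy}, and put $I_0=\{\sigma\in I:\iota_\sigma\in\Pi\}$. By uniqueness, the $\iota_\sigma$ commute with $G_{\Q_p}$, so \eqref{conj} holds.

Choose $e$ as in Lemma \ref{permute}. Choose the isomorphism of coefficient fields so that $\psi$ has Hodge--Tate weight $1$ at $v$. Then fix $Q$ and $B_m$ as in section \ref{subsec:graded}. By Lemma \ref{free}, $Q_m$ acts faithfully on $\psi\otimes B_m$. By the good reduction just noted, $G_K\to Q$ is unramified outside a finite set $S$, so Proposition \ref{half} applies.

Let $\delta$ be as in Lemma \ref{separate}, and put $d=[K:\Q]$. Fix $k\geq3$ for which the conclusions of Lemma \ref{free} and Proposition \ref{half} hold, and for which
\begin{equation}\label{kchoice}
2kd\,(1-\delta)^{\lfloor k/d\rfloor}\leq\tfrac14.
\end{equation}

Finally, apply Proposition \ref{apartment} with $\cE_0=\{\iota_\sigma e:\sigma\in I\}$. This fixes the tame level. Write $U=U_k(Y_m)$. Composing $\xi$ with an equivariant projection onto the module $T$ of Lemma \ref{free} gives a $\Pi$-equivariant map
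\[
q:\gr_kU\otimes\Qb_p\to T.
\]
We now let $m$ tend to infinity, and note that $M=o(h)$.

\subsection{The image of the fundamental group of $Z_m$}

Let $C\subset\bigoplus_\sigma T$ be the image of $C_{Z_m}\otimes\Qb_p$ under $q$. Let $T'$ be the space of $t\in T$ such that $(\iota_\sigma t)_{\sigma\in I_0}$, extended by zero, lies in $C$. It is stable under $G_{K_v}$. We claim that
\begin{equation}\label{claim}
\dim T'\geq\bigl(\tfrac34-o(1)\bigr)\dim T.
\end{equation}

Let $D$ be the space of classes $x$ as in Lemma \ref{monodromy}(2) which are supported on $\{e\}$. Its image in $B_m^*$ has codimension $O(M)$. For $\sigma\in I-I_0$, let $D_\sigma\subset D$ be the subspace killing $\iota_\sigma^{-1}B_m$. By Lemma \ref{separate}, its image in $B_m^*$ has codimension at most $(1-\delta)h+O(M)$.

Let $x_1,\dots,x_k\in D$. The classes $\iota_\sigma x_i$ are supported on $\cE_0$. So, by Proposition \ref{apartment}, $C$ contains the vector whose component at $\sigma\in I$ is the projection to $T$ of
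\[
[\,\overline{\iota_\sigma x_1},\dots,\overline{\iota_\sigma x_k}\,],
\]
and whose other components are zero. For $\sigma\in I_0$, this component is $\iota_\sigma$ applied to the one at $v$. For $\sigma\in I-I_0$, it vanishes as soon as one $x_i$ lies in $D_\sigma$.

Assign to each $\sigma\in I-I_0$ its own block of $\lfloor k/d\rfloor$ positions. Consider the tensors $\bar x_1\otimes\dots\otimes\bar x_k$ in which every block has an entry from the corresponding $D_\sigma$. They span a subspace of $(B_m^*)^{\otimes k}$ of codimension at most
\[
\bigl(d(1-\delta)^{\lfloor k/d\rfloor}+o(1)\bigr)h^k.
\]
Bracketing and projecting maps $(B_m^*)^{\otimes k}$ onto $T$, and maps this subspace into $T'$. Since $\dim T\geq h^k/2k$, the claim follows from \eqref{kchoice}.

\subsection{The contradiction}

Let $S'\supset S$ be a finite set outside which all the $Y_m$ have good reduction. By Theorem \ref{liu}(2) and Lemma \ref{section}, $G_K$ acts on all the groups $H_1(Y_m,\Q_p)$ through one compact $p$-adic Lie group. So over a fixed finite extension $K'$ it acts through a pro-$p$ group. D\'evissage of a lattice modulo $p$ gives
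\[
h^1(G_{K,S'},\gr_jU)\leq\dim H^1(G_{K',S'},\mathbb F_p)\cdot\dim\gr_jU=O(h^j).
\]
By Proposition \ref{CKineq}, the global classes have codimension $O(h^{k-1})$ in $H^1_e(C_{Z_m})$. The same is then true in its quotient $H^1_e(C)$.

All the Hodge--Tate weights of $T'$ at $v$ equal $k$. So $H^1(K_v,T')=H^1_e(T')$ has dimension $\dim T'$. It injects into $H^1(K_v,T)$, and $\Delta$ maps it into $H^1_e(C)$.

Since $k\geq3$, we have $H^1(K_w,T)=0$ for all $w\nmid p$. So global classes with coefficients in $T$ are trivial at these places, and in particular come from $G_{K,S}$. Together with \eqref{claim}, this gives
\[
\beta(\psi^k\otimes R_m)=\beta(T)\geq\frac{\dim T'-O(h^{k-1})}{\dim T}\geq\frac34-o(1).
\]
This contradicts Proposition \ref{half}, and proves Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{cor}}

After a finite extension of $K$, there is a Galois \'etale cover $X'\to X$ which is also a finite \'etale cover of a component $X_0$ of some $\Sh_\cK$. Every locally geometric section of $X$ lifts to one of the finitely many twists of $X'$ which have adelic points. Let $L$ be a finite extension over which all these twists are trivial.

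Restricting to $G_L$ and pushing forward gives a locally geometric section of $X_0$. If $p$ splits completely in $L$ and $v'$ is a place of $L$ above $v$, it follows that $X(K_v)^{\mathrm{fd}}$ lies in the image of $X_0(L_{v'})^{\mathrm{fd}}$ under the correspondence $X'$. Finite \'etale correspondences preserve finite sets and proper totally geodesic subvarieties. The result now follows from \eqref{fd} and Theorem \ref{main}. \qed

\end{document}
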